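\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Vortex rings with swirl]{The Callegari--Ting law and reversal of thin vortex rings with swirl for the 3D Navier--Stokes equations}
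\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study thin vortex rings with swirl for the incompressible Navier--Stokes equations in $\R^3$ at large Reynolds number. The core has radius $\ep$. It carries a decreasing vorticity profile and an axial jet of arbitrary shape, which may be faster than the flow around the core. The viscosity may be as small as a multiple of $\ep^2$. For an open set of well-prepared axisymmetric data, we prove that the solution stays smooth for any prescribed number of core diffusion times, that both profiles follow the planar heat equation, and that the ring travels at the speed predicted by Saffman, Widnall--Bliss--Zalay and Callegari--Ting. To our knowledge this is the first rigorous derivation of that law in the presence of axial flow. As an application, we obtain rings which first move against their impulse, then stop and turn around.
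\end{abstract}

\maketitle
{\small{\bf Keywords:} Navier--Stokes equations, vortex ring, swirl, Callegari--Ting law, positive commutator.}

\section{Introduction}

We consider the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u=-\nabla\mathsf p+\nu\Delta u,\qquad \dv u=0\qquad\text{in }\R^3\times\R_+,
\end{equation}
for axisymmetric fields $u=u_re_r+u_\theta e_\theta+u_ze_z$. Such a field is determined by its swirl $u_\theta$ and by $\omega_\theta=\partial_zu_r-\partial_ru_z$. With $\Delta_5=\partial_r^2+\frac3r\partial_r+\partial_z^2$ and $\cL=\partial_t+u_r\partial_r+u_z\partial_z-\nu\Delta_5$, they satisfy
\begin{equation}\label{axi}
\cL\Big(\frac{\omega_\theta}r\Big)=\frac{\partial_z(ru_\theta)^2}{r^4},\qquad \cL(ru_\theta)=-\frac{4\nu}r\partial_r(ru_\theta).
\end{equation}

\subsection{Background}
By the classical work of Helmholtz and Kelvin, a ring of unit radius, unit circulation and thickness $\ep$ moves at speed $\frac1{4\pi}|\ln\ep|+O(1)$. This is the circular case of the binormal law for vortex filaments. Real filaments often carry a jet along their core, which for a ring means $u_\theta\ne0$. Saffman \cite{Sa}, Widnall, Bliss and Zalay \cite{WBZ}, and Moore and Saffman \cite{MS} found formally that the jet slows the ring down, and that a strong jet reverses its direction. Callegari and Ting \cite{CT} derived by matched asymptotics a closed model in the regime $\nu\sim\ep^2$, where motion and core diffusion share one time scale. In their model the vorticity and the jet diffuse, and both enter the speed. We refer to \cite{Gi} for a recent formal treatment and further references.

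The rigorous theory of time-dependent rings has been developed without swirl. For the Euler equations we mention \cite{BCM0} and the global result \cite{GJZ} for one ring, and \cite{DDMW} for leapfrogging. Viscous rings were treated in \cite{BCM}, and Gallay and \v Sver\'ak \cite{GS} justified the Kelvin--Saffman speed, constant term included, at large Reynolds number. For general curves, the result of \cite{JS} assumes that the vorticity stays concentrated, and that of \cite{FIV} requires a small Reynolds number. With swirl there are constructions of steady or rigidly moving Euler flows, see \cite{Tu,CWZ,RS,QW}. We know of no result on the evolution of a thin viscous ring with axial flow at large Reynolds number.

The obstruction is the source term in \eqref{axi}. It destroys the sign and the a priori $L^p$ bounds of $\omega_\theta/r$, on which the swirl-free arguments rest, and with them the classical proof of global regularity. It also makes Arnold's energy--Casimir form indefinite \cite{SH}. In this paper we overcome these difficulties and justify the Callegari--Ting model for rings.

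\subsection{Main result}
We take the circulation and the radius of the ring equal to one, so that $1/\nu$ is the Reynolds number. Let $\ep$ be the core radius, $S>0$ the swirl number and $Z(t)$ the height of the ring. Define core variables and profiles $\xi(x,\tau)$, $\sigma(x,\tau)$ by
\begin{equation}\label{var}
x_1=\frac{r^2-1}{2\ep},\quad x_2=\frac{z-Z(t)}\ep,\quad \tau=\frac{\nu t}{\ep^2},\qquad
\omega_\theta=\frac r{\ep^2}\,\xi,\quad u_\theta=\frac S{\ep r}\,\sigma .
\end{equation}
Here $x$ ranges over $\mathbb H=\{1+2\ep x_1>0\}$. We put
\[
\beta=\ep S^2,\qquad h=\ep+\beta,\qquad L=|\ln\ep|,
\]
and we assume that, for an arbitrary fixed $K\ge1$,
\begin{equation}\label{regime}
K^{-1}h^2\le\nu\le\ep^{1/K}.
\end{equation}

Radial functions are regarded as functions of $P=|x|^2$, and a prime on them denotes $\partial_P$. We fix smooth radial functions $\xi_{\rm in},\sigma_{\rm in}$ such that, for some positive constants $c_0$ and $C_k$,
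\begin{equation}\label{prof}
\int_{\R^2}\xi_{\rm in}=1,\qquad -\xi_{\rm in}'\ge c_0e^{-P/4},\qquad |\partial_P^k\xi_{\rm in}|+|\partial_P^k\sigma_{\rm in}|\le C_ke^{-P/4}\quad(k\ge0).
\end{equation}
No sign, monotonicity or smallness is required of $\sigma_{\rm in}$. The Callegari--Ting model predicts the profiles $\xi_0=e^{\tau\Delta}\xi_{\rm in}$, $\sigma_0=e^{\tau\Delta}\sigma_{\rm in}$ and the speed
\begin{equation}\label{CTlaw}
U(\tau)=\frac1{4\pi}\Big(\ln\frac8\ep-\frac12+\iint\ln\frac1{|x-x'|}\,\xi_0(x,\tau)\xi_0(x',\tau)\,dx\,dx'\Big)-S^2\int\sigma_0(x,\tau)^2dx .
\end{equation}
Our first result confirms this prediction.

\begin{theorem}\label{main}
Assume \eqref{prof} and let $K\ge1$, $T>0$. There are positive constants $N,C,\ep_0$ such that, whenever $\ep<\ep_0$ and \eqref{regime} holds, there exist $\xi^*,\sigma^*\in C_c^\infty(\mathbb H)$ with
\[
|\xi^*-\xi_{\rm in}|+|\sigma^*-\sigma_{\rm in}|\le Che^{-|x|^2/8}
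\]
and the following property. Let $u(0)$ be the finite energy axisymmetric field given by \eqref{var}, with $Z(0)=0$ and smooth profiles supported in $\{|x|\le1/(4\ep)\}$ that satisfy
\begin{equation}\label{data}
|\xi(0)-\xi^*|+|\sigma(0)-\sigma^*|+|\nabla(\sigma(0)-\sigma^*)|\le\ep^Ne^{-|x|^2/4}.
\end{equation}
Then the solution of \eqref{NS} is smooth for $0\le t\le T\ep^2/\nu$, and there is a $C^1$ function $Z$ with $Z(0)=0$ such that, on this interval:
\begin{enumerate}
\item $\|\xi-\xi_0\|_{L^1\cap L^2(\mathbb H)}+\|\sigma-\sigma_0\|_{L^2(\mathbb H)}\le Ch$;
\item $|\xi|+|\sigma|\le e^{-L^2/C}$ for $|x|\ge L$;
\item $|\dot Z(t)-U(\tau)|\le Ch^2L/\ep$.
\end{enumerate}
\end{theorem}

\begin{remark}
The regime of \cite{CT} is $\nu=\bar\nu\ep^2$ with $\bar\nu$ and $S$ fixed. There the theorem covers any fixed interval of physical time, and the error in the speed is $O(\ep|\ln\ep|)$. During this time the ring travels a distance of order $|\ln\ep|$ and its core makes about $\ep^{-2}$ turns. The scale-invariant size of the swirl, $\|ru_\theta\|_\infty/\nu$, is of order $\ep^{-3}$.
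\end{remark}

\begin{remark}
The data are well prepared: $(\xi^*,\sigma^*)$ contains the deformation of the core caused by curvature, and the perturbations in \eqref{data} are axisymmetric and polynomially small. We make no claim for unprepared cores or for $\nu\ll h^2$. Without swirl, \cite{GS} reaches longer times, starting from a singular filament.
\end{remark}

The proof compares the solution with a high order approximate solution, built in the manner of \cite{Ga,GS,DG}, and uses Arnold's quadratic form as in \cite{GS0,GS}. To localize the solution we measure distances in coordinates adapted to the anisotropic Biot--Savart law, so that the fast self-induced velocity is tangent to the level sets of the distance. A linear change of variables is used for this purpose in \cite{CFQW} for helical vortices, and weights adapted to stream lines appear in \cite{GS}.

The new difficulty is the coupling between swirl and vorticity. It loses a derivative, and its size $\beta$ can be as large as $\nu^{1/2}$, whereas we follow the flow for $\nu^{-1}$ turnover times. A direct estimate therefore loses a factor at least $e^{C/\sqrt\nu}$. We first remove the derivative loss by a change of unknown. After this, Arnold's form is conserved up to the interaction with a single, almost passive scalar. That interaction is nonlocal and still of size $\beta$. We control it by a bounded operator whose commutator with the differential rotation is positive, following Kato's method \cite{Ka}; the multipliers used near Couette flow in \cite{BGM} are similar in spirit. The remaining loss is a fixed power of $\ep$.

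\subsection{An example of a ring that turns around}
The Batchelor core is given by $\xi_{\rm in}=\frac1{4\pi}e^{-|x|^2/4}$ and $\sigma_{\rm in}=e^{-|x|^2/4}$. When $S^2$ is of order $L$, the jet changes the binormal law at leading order.

\begin{theorem}\label{reverse}
Fix $b>1$ and $T>b-1$. Take the Batchelor core, $S^2=bL/(8\pi^2)$ and $\nu=\ep^2L^2$. For small $\ep$ the solutions of Theorem \ref{main} satisfy, uniformly for $\tau\in[0,T]$,
\[
\dot Z=\frac L{4\pi}\Big(1-\frac b{1+\tau}\Big)+O(1),\qquad Z=\frac{\tau-b\ln(1+\tau)}{4\pi L}+O(L^{-2}).
\]
Thus the ring moves against its impulse until $\tau=b-1+O(1/L)$, and in the direction of its impulse afterwards.
\end{theorem}

The paper is organized as follows. Section 2 contains the preliminaries and the approximate solution. In Section 3 we localize the vorticity and the swirl. Section 4 contains the energy estimates and the proof of Theorem \ref{main}. Theorem \ref{reverse} is proved in Section 5.

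\section{Preliminaries and construction of the approximate solution}

We assume \eqref{regime} throughout. The integer $N$ is chosen at the end of the proof. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend on the profiles, $K$ and $T$, but \emph{not on $N$}; the threshold $\ep_0$ may depend on $N$. The letter $k$ in $L^k$ or $\la x\ra^k$ denotes an unspecified exponent. We write $o(1)$ for a quantity bounded by a positive power of $\ep$, and $o(\nu)=\nu\,o(1)$. A quantity is \emph{negligible} if it is $O(\ep^n)$ for all $n$. Note that
\[
h^2\lesssim\nu,\qquad hL^k=o(1),\qquad \ep^3L^k=o(\nu),\qquad t\le KT .
\]
We denote by $\|\cdot\|$ and $\la\cdot,\cdot\ra$ the norm and product of $L^2(\R^2)$, by $\alpha$ the polar angle and by $\Pi$ the angular mean. We set $\{f_1,f_2\}=\nabla^\perp f_1\cdot\nabla f_2$ with $\nabla^\perp=(-\partial_2,\partial_1)$. Finally $\chi_R=\chi(|\cdot|/R)$, where $\chi$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

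\subsection{The equations and the expansion of Green's function}
Let $\psi$ be the Stokes stream function, so that $ru_r=-\partial_z\psi$ and $ru_z=\partial_r\psi$. Put $V=\ep\dot Z$ and $\Phi=\psi-Vx_1$. Since $r^2=1+2\ep x_1$, system \eqref{axi} becomes
\begin{equation}\label{sys}
\begin{cases}
\nu\partial_\tau\xi+\{\Phi,\xi\}=\beta r^{-4}\partial_2(\sigma^2)+\nu D_1\xi,\\
\nu\partial_\tau\sigma+\{\Phi,\sigma\}=\nu D_0\sigma,
\end{cases}
\qquad D_0=r^2\partial_1^2+\partial_2^2,\quad D_1=D_0+4\ep\partial_1,
\end{equation}
with $-(\partial_1^2+r^{-2}\partial_2^2)\psi=\xi$. We have $\psi=G\xi$, where $G$ is the classical kernel (see \cite{GS})
\[
G(x,x')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{(r-r')^2+(z-z')^2}{rr'}\Big),\qquad
F(\varsigma)=\int_0^{\pi/2}\frac{\cos2t\,dt}{\sqrt{\sin^2t+\varsigma/4}} .
\]
Near $0$ one has $F(\varsigma)=-\frac12F_1(\varsigma)\ln\varsigma+F_2(\varsigma)$, with $F_1,F_2$ analytic, $F_1(0)=1$ and $F_2(0)=\ln8-2$. Let $d=x-x'$. As $r-r'=2\ep d_1/(r+r')$, it follows that for small $\ep x,\ep x'$
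\begin{equation}\label{Gform}
G=(L-\ln|d|)\,Q_1(\ep x,\ep x')+Q_2(\ep x,\ep x',d/|d|),
\end{equation}
with smooth functions $Q_1,Q_2$. Taylor's formula gives $G\sim c_\ep+\sum_{n\ge0}G_n$, where $c_\ep=\frac1{2\pi}(\ln\frac8\ep-2)$, each $G_n/\ep^n$ is affine in $L$, and
\begin{equation}\label{G01}
G_0=-\frac{\ln|d|}{2\pi},\qquad G_1=\frac{\ep(x_1+x_1')}{4\pi}\Big(\ln\frac8{\ep|d|}-1+\frac{d_1^2}{|d|^2}\Big).
\end{equation}
For $|x|,|x'|\lesssim L$, the remainder after $G_n$ and its derivatives at fixed $d$ are bounded by $C_n\ep^{n+1}L^k(1+|\ln|d||)$. In the same region
\begin{equation}\label{Gder}
|\nabla G|\lesssim|d|^{-1},\qquad (\partial_{x_1}+\partial_{x_1'})G=\frac{\ep L}{2\pi}+O\big(\ep(1+|\ln|d||)\big).
\end{equation}
Each of $G$ and $G_n$ is symmetric, depends on $x_2,x_2'$ only through $d_2$, and is even in $d_2$.

Hence $\int f\partial_2Gf=0$. Also, the adjoint of $D_1$ annihilates $1$, $x_1$ and $x_2$. So if $f,\tilde f$ are compactly supported and
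\[
\mathrm{Res}=\nu\partial_\tau f+\{Gf-Vx_1,f\}-\beta r^{-4}\partial_2(\tilde f^2)-\nu D_1f,
\]
then
\begin{equation}\label{mom}
\begin{gathered}
\int\mathrm{Res}=\nu\frac d{d\tau}\int f,\qquad \int x_1\mathrm{Res}=\nu\frac d{d\tau}\int x_1f,\\
\int x_2\mathrm{Res}=\nu\frac d{d\tau}\int x_2f+\big(V-\mathcal V(f,\tilde f)\big)\int f,\qquad
\mathcal V(f,\tilde f):=\frac{\int f\partial_1Gf-\beta\int r^{-4}\tilde f^2}{\int f}.
\end{gathered}
\end{equation}

\subsection{The radial profiles}
Let $g=\exp(-\frac{|x|^2}{4(1+\tau)})$. Let $\cP$ be the space of smooth functions on $\R^2\times[0,T]$ all of whose derivatives grow at most polynomially, and let $\cS=g\cP$. Substituting $x'=x-d$, we see that $G_n$ maps $\cS$ into $\cP$. By Duhamel's formula, the heat equation with zero data and a source in $\cS$ has its solution in $\cS$.

The functions $\partial_P^k\xi_0$ and $\partial_P^k\sigma_0$ solve the radial heat equation in dimension $2+2k$. By comparison with Gaussians they are $O(g)$, and $-\xi_0'\approx g$. Set
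\[
\psi_0=G_0\xi_0,\qquad \Omega=-2\psi_0'=\frac12\int_0^1\xi_0(tP)\,dt,\qquad \cT_0=\{\psi_0,\cdot\}=-\Omega\partial_\alpha .
\]
Differentiating under the integral, and using the heat equation for the last identity, we get
\begin{equation}\label{Om}
\Omega\approx\la P\ra^{-1},\qquad (1/\Omega)'\approx1,\qquad |(1/\Omega)''|\lesssim\la P\ra^{-1},\qquad \partial_\tau\Omega=2\xi_0'.
\end{equation}
We define
\[
A=\xi_0'/\psi_0',\qquad c=\sigma_0'/\xi_0',\qquad \|f\|_A=\|A^{-1/2}f\| .
\]
Then $c$ is bounded and $c,1/\Omega\in\cP$. Since $A=-2\xi_0'/\Omega$ and $(\partial_\tau-\Delta)\xi_0'=4\xi_0''$, we have
\begin{equation}\label{Aprop}
A\approx\la x\ra^2g,\qquad |\nabla A|\lesssim\la x\ra A,\qquad |(\partial_\tau-\Delta)A|\lesssim A .
\end{equation}
The next two lemmas are essentially contained in \cite{GS0,Ga}. We include short proofs.

\begin{lemma}\label{arnold}
On functions with $\Pi f=0$, the form $\|f\|_A^2-\la G_0f,f\ra$ is nonnegative, with kernel spanned by $\partial_1\xi_0$ and $\partial_2\xi_0$. For all $f$,
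\[
\|f\|_A^2-\la G_0f,f\ra\ge c_1\|f\|_A^2-C\|\Pi f\|_A^2-C\Big|\int xf\Big|^2,\qquad c_1>0.
\]
\end{lemma}

\begin{proof}
The operator $A^{1/2}G_0A^{1/2}$ is Hilbert--Schmidt. On the angular mode $m\ne0$, the radial kernel of $G_0$ is $\frac1{2|m|}(\min(\rho,\rho')/\max(\rho,\rho'))^{|m|}$, where $\rho=|x|$. The identity $G_0\partial_i\xi_0=\partial_i\xi_0/A$ provides a positive eigenfunction with eigenvalue $1$ on the modes $m=\pm1$. By the Perron--Frobenius theorem, this eigenvalue is the largest and is simple on each of them. Comparing kernels, the norm on mode $m$ is at most $1/|m|$. Since $\int x_i\partial_j\xi_0=-\delta_{ij}$, the inequality follows, uniformly in $\tau$ by continuity.
\end{proof}

Let $\cS_0=\{f\in\cS:\Pi f=0,\ \int xf=0\}$ and $\Lambda f=\{\psi_0,f\}+\{G_0f,\xi_0\}=\cT_0(f-AG_0f)$. On functions with zero angular mean, $\cT_0$ has the inverse
\[
\cT_0^{-1}f=-\frac1{2\pi\Omega}\int_0^{2\pi}t\,f(e^{it}x)\,dt,
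\]
which preserves $\cS$ and $\cP$.

\begin{lemma}\label{inv}
For every $F\in\cS_0$ there is a unique $f\in\cS_0$ with $\Lambda f=F$. If $F$ is odd in $x_2$, then $f$ is even in $x_2$. If $F$ is odd in $x$, so is $f$.
\end{lemma}

\begin{proof}
We must solve $f-AG_0f=\tilde F:=\cT_0^{-1}F$. The solvability conditions are $\la\tilde F,\partial_i\xi_0/A\ra=-\int\Omega x_i\tilde F=0$, which are equivalent to $\int xF=0$. Lemma \ref{arnold} and the Fredholm alternative give a unique solution with $\|f\|_A<\infty$, $\Pi f=0$ and $\int xf=0$. The operator $A^{1/2}G_0A^{1/2}$ depends smoothly on $\tau$, hence so does $A^{-1/2}f\in L^2$. Thus $G_0f$ and its $\tau$-derivatives are bounded, and elliptic regularity in $f=\tilde F+AG_0f$ gives $f\in\cS$. The symmetries follow from uniqueness.
\end{proof}

\subsection{Derivation of the motion law}
Let $D=B_{20L}$. We write $f=O_P(\mu)$ if every space-time derivative of $f$ is $O(\mu\la x\ra^k)$ on $D$, and $f=O_G(\mu)$ if every such derivative is $O(\mu\la x\ra^kg^{3/4})$ on $D$.

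\begin{proposition}\label{approx}
For each $N$ there are $\xi^a,\sigma^a\in\cS$, $\Phi^a\in\cP$ and $V^a(\tau)$ with the following properties. The functions $\hat\xi^a=\chi_L\xi^a$, $\hat\sigma^a=\chi_{3L}\sigma^a$ and $\Phi^a$ solve \eqref{sys} up to errors $O_G(\ep^N)$, and
\begin{gather}
|\nabla(G\hat\xi^a-V^ax_1-\Phi^a)|\lesssim\ep^N\ \text{ on }B_{21L},\qquad \int\xi^a=1,\qquad\int x\xi^a=0,\label{ap1}\\
\xi^a-\xi_0,\ \sigma^a-\sigma_0=O_G(h),\qquad V^a=\ep U+O(h^2L)=\mathcal V(\hat\xi^a,\hat\sigma^a)+O(\ep^N).\label{ap2}
\end{gather}
\end{proposition}

\begin{proof}
We look for formal series $\xi=\sum\xi_n$, $\sigma=\sum\sigma_n$ and $V=\sum_{n\ge1}V_n$. The $n$-th terms are homogeneous polynomials of degree $n$ in $(\ep,\beta)$. Their coefficients are formal power series in $\nu$, whose own coefficients are polynomials in $L$ with values in $\cS$ (in $C^\infty[0,T]$ for $V_n$). Put $\Phi_n=\sum_{i+j=n}G_i\xi_j-V_nx_1$. At degree $n\ge1$, system \eqref{sys} reads
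\begin{align}
\nu(\partial_\tau-\Delta)\xi_n+\Lambda\xi_n&=\mathsf F_n+V_n\partial_2\xi_0,\label{n1}\\
\nu(\partial_\tau-\Delta)\sigma_n+\cT_0\sigma_n&=\tilde{\mathsf F}_n-\{G_0\xi_n-V_nx_1,\sigma_0\},\label{n2}
\end{align}
where $\mathsf F_n,\tilde{\mathsf F}_n$ involve only terms of lower degree. Suppose those terms are known, that their $\nu^0$ coefficients are even in $x_2$, and that $\int\xi_j=\delta_{j0}$ and $\int x\xi_j=0$.

The first two identities in \eqref{mom} hold degree by degree. Applied to $\sum_{j<n}\xi_j$, they give $\int\mathsf F_n=\int x_1\mathsf F_n=0$. We choose $V_n=\int x_2\mathsf F_n$. The $\nu^0$ coefficients of $\mathsf F_n$ and $\tilde{\mathsf F}_n$ are odd in $x_2$, so their angular means are divisible by $\nu$. We may therefore define $\Pi\xi_n$ and $\Pi\sigma_n$ as the solutions of the heat equation with zero data and sources $\nu^{-1}\Pi\mathsf F_n$ and $\nu^{-1}\Pi\tilde{\mathsf F}_n$. Since $\partial_\tau-\Delta$ preserves $\cS_0$, the rest of \eqref{n1} is solved by
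\[
(1-\Pi)\xi_n=\sum_{j\ge0}\big(-\nu\Lambda^{-1}(\partial_\tau-\Delta)\big)^j\Lambda^{-1}\big((1-\Pi)\mathsf F_n+V_n\partial_2\xi_0\big).
\]
We solve the rest of \eqref{n2} in the same way with $\cT_0^{-1}$, noting that $\Pi\{\cdot,\sigma_0\}=0$. The induction hypotheses are preserved.

At degree one,
\[
\mathsf F_1=-\{G_1\xi_0,\xi_0\}+\beta\partial_2(\sigma_0^2)+\nu\ep(2x_1\partial_1^2+4\partial_1)\xi_0 .
\]
Hence, by \eqref{G01},
\[
V_1=\frac12\iint(\partial_{x_1}+\partial_{x_1'})G_1\;\xi_0(x)\xi_0(x')-\beta\int\sigma_0^2=\ep U,
\]
because $d_1^2/|d|^2$ has angular mean $\frac12$. Both $G_1\xi_0$ and $V_1x_1$ depend on $L$ only through the term $\ep Lx_1/4\pi$. It follows that
\begin{equation}\label{logs}
\begin{gathered}
\xi_1,\sigma_1,\Phi_1\text{ are odd in $x$ and independent of $L$,}\\
\xi_2,\sigma_2,\Phi_2,V_2\text{ are affine in $L$.}
\end{gathered}
\end{equation}

Now truncate all the series at a high order in $(\ep,\beta)$ and in $\nu$. Since $h+\nu\lesssim\ep^{1/2K}$, and since the cut-offs produce negligible errors, we obtain the bound on the residual and \eqref{ap1}. The terms of degree at least three are bounded by $C_Nh^3L^{k_N}\le h^2$ on $D$, which is why the constants do not depend on $N$. The last equality in \eqref{ap2} follows from \eqref{mom} and \eqref{ap1}.
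\end{proof}

We take $(\xi^*,\sigma^*)=\chi_L(\xi^a,\sigma^a)|_{\tau=0}$ in Theorem \ref{main}.

\subsection{Coordinates adapted to the stream lines}
Define
\[
\kappa=2\chi_L\sigma_0,\qquad R=\kappa cA .
\]

\begin{lemma}\label{straight}
There are area-preserving diffeomorphisms $x=\Theta_\tau(y)$ of $\R^2$, with $\Theta-\mathrm{id}=O_P(h)$, and a radial function $\Psi$, such that on $D$
\begin{gather}
|\nabla(\Phi^a\circ\Theta-\Psi)|=o(\nu),\qquad \Psi-\psi_0=O_P(h^2L),\label{st1}\\
\hat\xi^a\circ\Theta=\xi_0-\beta y_1R+O_G(\nu L),\qquad \hat\sigma^a\circ\Theta=\sigma_0+O_G(\nu L).\label{st2}
\end{gather}
Moreover $\Psi-\psi_0$ is supported in $B_{60L}$, and each of its derivatives is $O(h^2L^k)$.
\end{lemma}

\begin{proof}
Here $\xi_n,\sigma_n,\Phi_n$ denote the truncated terms. Put
\[
\vartheta_1=\cT_0^{-1}\Phi_1,\qquad \tilde\Phi_2=\Phi_2+\tfrac12\{\vartheta_1,\Phi_1\},\qquad\vartheta_2=\cT_0^{-1}(1-\Pi)\tilde\Phi_2 .
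\]
Let $\Theta$ be the time-one flow of $\nabla^\perp\vartheta$, where $\vartheta=\chi_{30L}(\vartheta_1+\vartheta_2)$, and let $\Psi=\psi_0+\chi_{30L}\Pi\tilde\Phi_2$. From the expansion $f\circ\Theta=f+\{\vartheta,f\}+\frac12\{\vartheta,\{\vartheta,f\}\}+\cdots$ and \eqref{logs} we get \eqref{st1}, with an error of size $h^3L^k=o(\nu)$.

The degree one terms of $\xi^a\circ\Theta$ and $\sigma^a\circ\Theta$ are $\xi_1-A\Phi_1$ and $\sigma_1-cA\Phi_1$. They have zero angular mean. By \eqref{n1} and \eqref{n2},
\[
\cT_0(\xi_1-A\Phi_1)=\beta\partial_2(\sigma_0^2)+O_G(h\nu),\qquad \cT_0(\sigma_1-cA\Phi_1)=O_G(h\nu).
\]
Since $\cT_0(-2y_1\sigma_0cA)=\partial_2(\sigma_0^2)$, we obtain \eqref{st2}.
\end{proof}

On $D$ we have $|\Theta(y)|^2=|y|^2+o(1)$, so the weights $g$ and $A$ in the two coordinate systems are comparable. Poisson brackets are preserved by $\Theta$. In the variable $y$, both $D_0$ and $D_1$ have the form
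\begin{equation}\label{Dy}
\Delta+\dv(O_P(h)\nabla)+O_P(h)\cdot\nabla ,
\end{equation}
with the same principal part. We write $\cT=\{\Psi,\cdot\}=-\Omega_h\partial_\alpha$.

\section{Localization of the vorticity and the swirl}

\subsection{The moving frame}
Let $u$ be the local smooth solution; it is continuous in time with values in every $H^k(\R^3)$. Set
\[
\hat\xi=\chi_L\xi,\qquad\hat\sigma=\chi_{3L}\sigma,\qquad \eta=\hat\xi-\hat\xi^a,\qquad\zeta=\hat\sigma-\hat\sigma^a .
\]
We define $Z$ by the differential equation $\ep\dot Z=\mathcal V(\hat\xi,\hat\sigma)$, $Z(0)=0$. Its right side is locally Lipschitz in $Z$ as long as $\int\hat\xi\ne0$. Put $\lambda=V-V^a$, and let $v$ be the meridional velocity generated by $(1-\chi_L)\xi$.

Let $M\ge4$, to be fixed before $N$. Let $[0,\tau_*)\subset[0,T]$ be the maximal interval on which $u$ is smooth, $Z$ is defined, and
\begin{equation}\label{boot}
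\|\eta\|_A+\|\eta\|_{L^4}+\|\zeta\|+\|v\|_{L^\infty}+\|v_r/r\|_{L^\infty}\le\ep^M .
\end{equation}
The left side is continuous in time. By \eqref{data}, $\tau_*>0$ when $N>M$. All estimates below are made on $[0,\tau_*)$.

From \eqref{Gder} and \eqref{ap2} we have
\begin{equation}\label{lam0}
|\lambda|\lesssim h(\|\eta\|_A+\|\zeta\|)+hL\Big|\int\eta\Big|+\ep^N .
\end{equation}
By \eqref{Gder} and H\"older's inequality, $|\nabla G\eta|\lesssim\ep^M$ on $B_{21L}$. So $|\nabla(\Phi-\Phi^a)|\lesssim\ep^M$ there. By \eqref{st1}, in the variable $y\in D$,
\begin{equation}\label{drift}
\nu\partial_\tau+\{\Phi,\cdot\}\quad\text{becomes}\quad\nu\partial_\tau+\cT+\mathbf d\cdot\nabla,\qquad\dv\mathbf d=0,\quad|\mathbf d|=o(\nu).
\end{equation}
Here $\mathbf d=\nabla^\perp(\Phi\circ\Theta-\Psi)-\nu(\nabla\Theta)^{-1}\partial_\tau\Theta$.

\subsection{Pointwise bounds}
Fix a smooth function $\mathsf m(r)>0$ on $(0,\infty)$, equal to $r^2$ for $r\le\frac14$ and to $1$ for $r\ge\frac12$. Let $\tilde\sigma=\sigma/\mathsf m$ and $\varrho=(r^2+(z-Z)^2)^{1/2}$.

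\begin{proposition}\label{loc}
There is $C_1$, independent of $M$ and $N$, such that
\begin{equation}\label{point}
|\xi|+|\tilde\sigma|\le\ep^{-C_1}g^{3/4}\ \text{ for }|x|\le6L,\qquad
|\xi|+|\tilde\sigma|\le e^{-L^2/C_1}e^{-\varrho/2}\ \text{ for }|x|\ge L .
\end{equation}
Consequently $\|v\|_{L^\infty}$ and $\|v_r/r\|_{L^\infty}$ are negligible, and $\|u\|_{L^\infty}$ is bounded on $[0,\tau_*)$.
\end{proposition}

\begin{proof}
Regard $\xi$ and $\tilde\sigma$ as smooth functions on $\R^4\times\R$, radial in the first variable. Then $\Delta_5$ is the Laplacian. By \eqref{axi},
\[
\cL\xi=\frac{2S^2\mathsf m^2}{r^4}\tilde\sigma\partial_z\tilde\sigma,\qquad
\cL\tilde\sigma=-\frac{\mathsf m_r}{\mathsf m}u_r\tilde\sigma+\nu\Big(\frac{2\mathsf m_r}{\mathsf m}-\frac4r\Big)\partial_r\tilde\sigma+\nu\,\frac{\mathsf m_{rr}-\mathsf m_r/r}{\mathsf m}\,\tilde\sigma .
\]
The last two coefficients vanish for $r\le\frac14$ and are $O(\nu)$. The function $\hat\xi$ is bounded in $L^1$ and is supported within distance $O(\ep L)$ of the circle $\{r=1,z=Z\}$. Together with \eqref{boot}, this gives $|u_r/r|\lesssim1$ for $r\le\frac12$, and $|u_r|+|u_z|\lesssim1$ for $\varrho\ge2$. Since $t\le KT$, the maximum principle yields $|\tilde\sigma|\lesssim1$.

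Let $W=(\xi,(1+S^2/\nu)\tilde\sigma)$. The two equations give $|\cL W|\lesssim\nu|\nabla W|+|W|$. Put $Y=|W|^\gamma$ with $\gamma=\frac76$. Where $W\neq0$,
\[
\cL Y\le\gamma|W|^{\gamma-1}|\cL W|-\nu\gamma(\gamma-1)|W|^{\gamma-2}|\nabla W|^2\le CY .
\]

We now build a supersolution. Let $j$ be smooth, concave and nondecreasing, with $j(P)=P$ for $P\le49L^2$, $j$ constant for $P\ge64L^2$, and $|Pj''|\lesssim1$. Extend $j(|y|^2)$ outside $D$ by its constant value. Let $j_\infty(\varrho)$ vanish for $\varrho\le2$, equal $\varrho-3$ for large $\varrho$, and have bounded derivatives. Set
\[
\bar Y=\exp\Big(C_0L(1+\tau)-\frac{7\,j(|y|^2)}{32(1+\tau)}-j_\infty(\varrho)\Big).
\]
For $y\in D$ we use $\frac{\ep^2}\nu\cL=\partial_\tau+\nu^{-1}\{\Phi,\cdot\}-D_1$. The term $\nu^{-1}\cT\bar Y$ vanishes because $\bar Y$ is radial in $y$. By \eqref{Dy}, \eqref{drift} and $P(j')^2\le j$,
\[
\frac{\ep^2}\nu\frac{\cL\bar Y}{\bar Y}\ge C_0L+\frac{7j}{32(1+\tau)^2}\Big(1-\frac78-o(1)\Big)-C\ge C_0L-C .
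\]
Outside $D$ the same quantity is at least $C_0L-C\frac{\ep^2}\nu(1+|\dot Z|)\ge C_0L-CL$, since $\ep|\dot Z|\lesssim hL$.

Initially $W$ is supported in $\{\varrho\le2\}$, and $1+S^2/\nu\lesssim\ep^{-3}$. So for $C_0$ large we have $Y\le\bar Y$ at $t=0$, and $\bar Y$ is a supersolution of the inequality satisfied by $Y$. On compact subintervals of $[0,\tau_*)$ the drift is bounded and $Y$ grows at most polynomially. The comparison principle therefore gives $Y\le\bar Y$, which implies \eqref{point}.

The bounds on $v$ and $u$ follow from the Biot--Savart law and from the following inequality of \cite{SY}: a swirl-free axisymmetric field with vorticity $\omega e_\theta$ satisfies $|v_r/r|\le C\,|\cdot|^{-2}*|\omega/r|$ in $\R^3$.
\end{proof}

\subsection{The localized equations}
Multiply \eqref{sys} by the cut-offs and write the commutators in divergence form. By \eqref{point}, the pair $(\hat\xi,\hat\sigma)$ solves \eqref{sys}, with the true $\Phi$, up to errors of the form $e+\dv\tilde e$. Here $\|e\|_A+\|\tilde e\|_A$ is negligible, because $g^{3/4}A^{-1/2}\lesssim g^{1/4}$. The error in the equation for $\hat\sigma$, which we call $e_0$, is supported in $\{|x|\ge3L\}$. Also, by Proposition \ref{loc} and \eqref{ap1},
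\begin{equation}\label{Phidiff}
\nabla(\Phi-\Phi^a)=\nabla(G\eta-\lambda x_1)+O(\ep^N)\quad\text{on }B_{21L} .
\end{equation}
By \eqref{mom} and the choice of $Z$, the time derivatives of $\int\hat\xi$ and $\int x\hat\xi$ are negligible. Hence
\begin{equation}\label{moments}
\Big|\int\eta\,dx\Big|+\Big|\int x\eta\,dx\Big|\lesssim\ep^N .
\end{equation}
From now on we fix $M=3C_1+9$, where we may assume $C_1\ge 1$.

\section{Energy estimates and proof of the main theorem}

In this section all functions are expressed in the variable $y$, unless stated otherwise.

\subsection{A change of unknowns}
Let $a=-y_2/\Omega$, so that $\cT_0a=y_1$. Define
\[
\cB f=\{a,\kappa f\}=\dv(\kappa f\nabla^\perp a),\qquad p=\eta-\beta\cB\zeta,\qquad s=\zeta-cp .
\]
By the Jacobi identity,
\begin{equation}\label{jac}
\cT_0\{a,f\}=\{y_1,f\}+\{a,\cT_0f\}.
\end{equation}
We measure the perturbation by
\[
\cN^2=\|p\|_A^2+\|\zeta\|^2+\ep^{2N-6},\qquad \cD^2=\cN^2+\|A^{1/2}\nabla(p/A)\|^2+\|\nabla\zeta\|^2 .
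\]
The last term in $\cN^2$ ensures that $\ep^NL^k=o(\nu)\cN$. By \eqref{Aprop}, \eqref{lam0} and \eqref{moments},
\begin{equation}\label{basic}
\|\nabla p\|_A\lesssim L\cD,\quad\|\la y\ra^k\nabla p\|\lesssim\cD,\quad\|\eta\|_A\lesssim\cN+\beta\cD,\quad|\lambda|\lesssim h(\cN+\beta\cD).
\end{equation}
Let $\phi=\chi_{7L}G\eta=\phi_1+\beta\phi_2$, where $\phi_1=\chi_{7L}Gp$ and $\phi_2=\chi_{7L}G\cB\zeta$. Here $G$ has kernel $G(\Theta y,\Theta y')$. By \eqref{Gform}, on $D\times D$,
\begin{equation}\label{Gy}
G(\Theta y,\Theta y')=c_\ep+G_0(y,y')+O\big(hL\la y\ra^k\la y'\ra^k(1+|\ln|y-y'||)\big).
\end{equation}

\begin{lemma}\label{phi}
The functions $\la y\ra^{-2}\nabla^j\phi_1$ for $j\le2$, and $\la y\ra^{-2}\nabla^j\phi_2$ for $j\le1$, are $O(\cN)$ in $L^2$. With one more derivative they are $O(\cD)$ in $L^2$.
\end{lemma}

\begin{proof}
Since $\int p=\int\eta=O(\ep^N)$, formula \eqref{Gy} gives $|Gp|\lesssim\ln(2+|y|)\cN$ on $D$. Next, $\cB\zeta=\dv F$ with $\|F\|_A\lesssim\cN$. The first bound in \eqref{Gder} gives $\|\la y\ra^{-2}G\dv F\|_{L^2(D)}\lesssim\cN$. The energy identity for $-(\partial_1^2+r^{-2}\partial_2^2)$ on $\mathbb H$ gives $\|\nabla G\dv F\|_{L^2(D)}\lesssim\|F\|$. The remaining bounds follow from interior elliptic estimates on unit balls.
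\end{proof}

Put $w=\kappa\{a,\phi\}=w_1+\beta w_2$, where $w_i=\kappa\{a,\phi_i\}$. Since $\kappa$ has Gaussian decay,
\begin{equation}\label{wb}
\|w_1\|_{H^1}+\|w_2\|\lesssim\cN,\qquad\|\nabla\partial_\alpha w_1\|+\|\nabla w_2\|\lesssim\cD,
\end{equation}
and the same holds after multiplying $w_i$ by any fixed function in $\cP$.

We call an error \emph{admissible} if it has the form $F+\dv\tilde F$ with
\[
\|F\|_A\lesssim\nu L\cN+\nu\cD,\qquad\|\tilde F\|_A\lesssim\nu\cN+o(\nu)\cD,
\]
and \emph{weakly admissible} if these bounds hold with $\|\cdot\|$ in place of $\|\cdot\|_A$. We write $\equiv$ and $\equiv_w$ for equality up to such errors.

\begin{proposition}\label{normal}
The new unknowns satisfy
\begin{align}
\nu\partial_\tau p+\cT(p-A\phi+\beta cAw)&\equiv\nu\Delta p+\lambda\partial_2\xi_0,\label{peq}\\
\nu\partial_\tau s+\cT(s-\beta c^2Aw)&\equiv_w\nu\Delta s.\label{seq}
\end{align}
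\end{proposition}

\begin{proof}
\textbf{Step 1: the equations for $\zeta$ and $\eta$.} Subtract the approximate equations from the localized ones, and write
\[
\{\Phi,\hat\xi\}-\{\Phi^a,\hat\xi^a\}=\{\Phi,\eta\}+\{\Phi-\Phi^a,\hat\xi^a\},
\]
and likewise for $\hat\sigma$. We use \eqref{drift}, \eqref{Phidiff} and \eqref{st2}, together with $\{\phi,\xi_0\}=-\cT_0(A\phi)$ and $\{\phi,\sigma_0\}=-\cT_0(cA\phi)$. This gives
\begin{equation}\label{zeq}
(\nu\partial_\tau+\cT)\zeta=\cT_0(cA\phi)+\nu D_0\zeta+\lambda\partial_2\sigma_0+F+e_0,\qquad\|F\|\lesssim\nu L\cN+\nu\cD .
\end{equation}
Indeed $F$ consists of $\mathbf d\cdot\nabla\zeta$, $\{\phi,O_G(\nu L)\}$, $\lambda\,O_G(h)$ and terms of size $\ep^N$. In the same way,
\begin{equation}\label{eeq}
(\nu\partial_\tau+\cT)\eta\equiv\cT_0(A\phi)+\beta\{\phi,y_1R\}+\beta\{y_1,\kappa\zeta\}+\nu D_1\eta+\lambda\partial_2\xi_0 .
\end{equation}
Here the drift is written as $\dv(\mathbf d\eta)$, and it remains to justify the swirl term. That term equals
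\[
\beta\dv\big(r^{-4}(2\hat\sigma^a\zeta+\zeta^2)\nabla^\perp\Theta_1\big).
\]
Its linear part is $\beta\{y_1,\kappa\zeta\}+\dv(O_G(h^2)\zeta)$. For the quadratic part, \eqref{point} gives $|\zeta|\lesssim\ep^{-C_1}g^{3/4}$. By the Gagliardo--Nirenberg inequality and \eqref{boot},
\[
\|\zeta^2\|_A\lesssim\ep^{-C_1}\Big(\int|\zeta|^{8/3}\Big)^{1/2}\lesssim\ep^{-C_1}\|\zeta\|\,\|\nabla\zeta\|^{1/3}\le\ep^{M/3-C_1}\cD=o(\nu)\cD .
\]

\textbf{Step 2: the equation for $p$.} Apply $\beta\cB$ to \eqref{zeq} and subtract the result from \eqref{eeq}. By \eqref{jac}, $\beta[\cT_0,\cB]\zeta=\beta\{y_1,\kappa\zeta\}$, which cancels the swirl term. The other new terms are admissible, for the following reasons.
\begin{itemize}
\item $\cB e_0=0$, because $\kappa$ and $e_0$ have disjoint supports.
\item $\beta\cB F$ and $\beta\lambda\cB\partial_2\sigma_0$ are divergences of fields with $\|\cdot\|_A$-norms $o(\nu)\cD$ and $O(\beta h)(\cN+\beta\cD)$.
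\item $\beta[\cT-\cT_0,\cB]$ is a first order operator with coefficients $O_G(h^3L)$.
\item $\beta\nu(D_1\cB-\cB D_0-\partial_\tau\cB)$ has order two and coefficients $O_G(\beta\nu)$, because $D_0$ and $D_1$ have the same principal part.
\item $\nu(D_1-\Delta)p$ is admissible by \eqref{Dy} and \eqref{basic}.
\end{itemize}
Since $\kappa cA=R$, we are left with
\[
(\nu\partial_\tau+\cT)p\equiv\cT_0(A\phi)+\beta\big(\{\phi,y_1R\}-\{a,\cT_0(R\phi)\}\big)+\nu\Delta p+\lambda\partial_2\xi_0 .
\]
Let $\dot R=R'/\psi_0'$, so that $\{f,R\}=-\dot R\,\cT_0f$ for every $f$. Then
\[
\{\phi,y_1R\}+\{y_1,R\phi\}=-\cT_0(\dot Ry_1\phi),\qquad\{a,R\phi\}=R\{a,\phi\}-\dot Ry_1\phi .
\]
Combining these identities with \eqref{jac},
\[
\{\phi,y_1R\}-\{a,\cT_0(R\phi)\}=-\cT_0(R\{a,\phi\})=-\cT_0(cAw).
\]
By \eqref{st1} and Lemma \ref{phi}, replacing $\cT_0$ with $\cT$ in the terms that contain $\phi$ or $w$ produces an admissible error. This proves \eqref{peq}.

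\textbf{Step 3: the equation for $s$.} Subtract $c$ times \eqref{peq} from \eqref{zeq}. The terms $\cT(cA\phi)$ cancel. So do the terms with $\lambda$, because $\partial_2\sigma_0=c\,\partial_2\xi_0$. The commutator $\nu[\partial_\tau-\Delta,c]p$ is $O(\nu\cD)$ in $L^2$. This gives \eqref{seq}.
\end{proof}

\subsection{A positive commutator}
The terms with $\beta w$ in \eqref{peq} and \eqref{seq} are much larger than $\nu$. We control them with the next lemma.

\begin{lemma}\label{mourre}
There are a symmetric operator $\cM=\cM(\tau)$ on $L^2(\R^2)$ and a seminorm $\cK=\cK(\tau)$ such that
\begin{gather}
\|\cM f\|\lesssim\|f\|,\qquad\|\nabla\cM f\|\lesssim\|\nabla f\|,\qquad|\la(\partial_\tau\cM)f,f\ra|\lesssim\|f\|\,\|\nabla f\|,\label{m1}\\
\la\cM f,\cT f\ra=\cK(f)^2,\label{m2}\\
|\la f,\cT\tilde f\ra|+|\la\cM f,\cT\tilde f\ra|\lesssim\cK(f)\,\|\nabla\tilde f\|^{1/2}\|\nabla\partial_\alpha\tilde f\|^{1/2}.\label{m3}
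\end{gather}
\end{lemma}

\begin{proof}
Let $q=1/\Omega_h(P)-1/\Omega_h(0)$ and $\ell=\ln q$. By \eqref{Om} and Lemma \ref{straight},
\[
\partial_Pq\approx1,\qquad|P\partial_P^2q|\lesssim1,\qquad|\partial_\tau q|\lesssim|y| .
\]
Thus $dy=J\,dq\,d\alpha$, with $J\approx1$ and $|\partial_\ell J|\lesssim1$. In terms of the angular Fourier coefficients $f_m$,
\[
\|\nabla f\|^2\approx\sum_m\int(|\partial_\ell f_m|^2+m^2|f_m|^2)\,d\ell .
\]
The function $q\Omega_h$ and its $\ell$-derivative are bounded. The definition of $q$ also gives the identity
\begin{equation}\label{res}
\Omega_h(\tilde q)-\Omega_h(q)=(q-\tilde q)\,\Omega_h(q)\Omega_h(\tilde q).
\end{equation}

Define
\[
Hf(q)=\mathrm{p.v.}\int_0^\infty\frac{e^{-|\ell-\tilde\ell|}}{q-\tilde q}f(\tilde q)\,d\tilde q .
\]
This is convolution in $\ell$ with the kernel $e^{-|\ell|}/(e^\ell-1)$. Both this kernel and its product with $e^{\ell/2}$ differ from $\ell^{-1}\mathbf 1_{|\ell|<1}$ by an integrable function. So $H$ is bounded on $L^2(d\ell)$ and commutes with $\partial_\ell$, and it is bounded and antisymmetric on $L^2(dq)$.

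Let $\mathcal H$ be the angular Fourier multiplier $-i\operatorname{sgn}m$. It is antisymmetric, and $\mathcal H\partial_\alpha=|\partial_\alpha|$. Set
\[
\cM=-J^{-1}\mathcal HH .
\]
This operator is symmetric on $L^2(dy)$ and kills the mode $m=0$, so the first two bounds in \eqref{m1} hold. In the variables $(q,\alpha)$ the form $\la\cM f,f\ra$ does not depend on $\tau$. At fixed $q$, the radius $|y|$ moves with speed $|\partial_\tau q|/(2|y|\partial_Pq)\lesssim1$. This gives the third bound.

Put $f^\sharp=|\partial_\alpha|^{1/2}f$. Symmetrizing in $(q,\tilde q)$ and using \eqref{res}, we find
\begin{align*}
\la\cM f,\cT f\ra=-\iint Hf^\sharp\,\Omega_hf^\sharp\,dq\,d\alpha
&=\frac12\iiint e^{-|\ell-\tilde\ell|}(q\Omega_hf^\sharp)(\ell,\alpha)\,(q\Omega_hf^\sharp)(\tilde\ell,\alpha)\,d\ell\,d\tilde\ell\,d\alpha\\
&=\int\|q\Omega_hf^\sharp\|_{H^{-1}(d\ell)}^2\,d\alpha=:\cK(f)^2,
\end{align*}
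since $\frac12e^{-|\ell|}$ is the kernel of $(1-\partial_\ell^2)^{-1}$. This is \eqref{m2}.

Let $[\tilde f]^2=\int\|\tilde f^\sharp\|_{H^1(d\ell)}^2d\alpha$. By the Cauchy--Schwarz inequality in $m$, we have $[\tilde f]^2\lesssim\|\nabla\tilde f\|\|\nabla\partial_\alpha\tilde f\|$. By duality in $\ell$,
\[
\Big|\iint f\,\cT\tilde f\,dq\,d\alpha\Big|\le\cK(f)\,[\tilde f].
\]
Applying this with $J\tilde f$ in place of $\tilde f$ bounds the first term of \eqref{m3}. For the second, \eqref{res} gives $H\Omega_h=\Omega_h\tilde H$, where $\tilde H\tilde f=H\tilde f+e^{-|\cdot|}*_\ell(q\Omega_h\tilde f)$. The operator $\tilde H$ is bounded on $H^1(d\ell)$, and
\[
\la\cM f,\cT\tilde f\ra=-\iint f\,\cT(\mathcal H\tilde H\tilde f)\,dq\,d\alpha .
\]
So the same estimate applies.
\end{proof}

\subsection{The energy estimate}

\begin{proposition}\label{energy}
There is $C_2$, independent of $N$, such that
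\[
\sup_{[0,\tau_*)}\cN^2+\int_0^{\tau_*}\cD^2\,d\tau\le\ep^{2N-C_2}.
\]
\end{proposition}

\begin{proof}
Define
\[
E_0=\tfrac12\|\Pi p\|_A^2,\quad E_1=\tfrac12\|p\|_A^2-\tfrac12\la\phi,\eta\ra,\quad E_2=\tfrac12\|s\|^2,\quad E_3=\tfrac12\la\cM s,s\ra,
\]
and $E=K_0E_0+E_1+E_2+\mu E_3+\ep^{2N-6}$, with a large constant $K_0$ and a small constant $\mu>0$.

\textbf{Step 1: coercivity.} Integrating by parts in the terms that contain $\cB\zeta$, and using Lemma \ref{phi}, we get $\la\phi,\eta\ra=\la\phi_1,p\ra+O(\beta\cN^2)$. By \eqref{Gy} and \eqref{moments}, this equals $\la G_0p,p\ra+o(1)\cN^2$. In the same way, \eqref{moments} and $\Theta-\mathrm{id}=O_P(h)$ give $|\int yp|\lesssim h\cN$. Also $\|p\|_A+\|s\|\approx\|p\|_A+\|\zeta\|$. By Lemma \ref{arnold} and \eqref{m1}, we have $E\approx\cN^2$ if $K_0$ is large and $\mu$ is small.

\textbf{Step 2: Arnold's form.} Set
\[
\cR=\nu L\cN^2+\nu\cN\cD+o(\nu)\cD^2 .
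\]
An admissible error tested against $f$ contributes $O(\cR)$, provided $\|A^{1/2}f\|\lesssim\cN$ and $\|A^{1/2}\nabla f\|\lesssim\cD$. A weakly admissible error does so provided $\|f\|\lesssim\cN$ and $\|\nabla f\|\lesssim\cD$.

In the variable $x$ the kernel $G$ is symmetric and independent of time. Since $\partial_\tau\Theta=O_P(h)$, it follows that
\[
\frac12\frac d{d\tau}\la\phi,\eta\ra=\la\phi,\partial_\tau\eta\ra+O(\cN\cD).
\]
Now use $\eta=p+\beta\cB\zeta$, $\la\phi,\cB f\ra=-\la w,f\ra$ and $\zeta=s+cp$. With $\Xi=p/A-\phi+\beta cw$, we obtain
\begin{equation}\label{dE1}
\nu\dot E_1=\la\Xi,\nu\partial_\tau p\ra+\beta\la w,\nu\partial_\tau s\ra-\frac\nu2\int(p/A)^2\partial_\tau A+O(\cR).
\end{equation}
Insert \eqref{peq}. Its transport term is $\cT(A\Xi)$, and $\la\Xi,\cT(A\Xi)\ra=0$ because $A$ is radial. For the viscous term,
\[
\la p/A,\Delta p\ra=-\|A^{1/2}\nabla(p/A)\|^2+\frac12\int(p/A)^2\Delta A .
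\]
By \eqref{Aprop}, the last integral combines with the one in \eqref{dE1} to give $O(\nu\cN^2)$. Moreover $\nu\la\phi-\beta cw,\Delta p\ra=O(\nu\cN\cD+\beta\nu\cD^2)$.

For the term with $\lambda$, note that $\la p/A,\partial_2\xi_0\ra=\la p,\partial_2\psi_0\ra=\la G_0p,\partial_2\xi_0\ra$. So \eqref{Gy} and Lemma \ref{phi} give $|\la\Xi,\partial_2\xi_0\ra|\lesssim hL\cN$. By \eqref{basic}, this term contributes $O(h^2L\cN(\cN+\beta\cD))=O(\cR)$.

Finally, \eqref{seq} and $\la w,\cT(c^2Aw)\ra=0$ give $\beta\la w,\nu\partial_\tau s\ra=\beta\la s,\cT w\ra+O(\cR)$. Altogether,
\begin{equation}\label{E1}
\nu\dot E_1\le-\nu\|A^{1/2}\nabla(p/A)\|^2+\beta\la s,\cT w\ra+C\cR .
\end{equation}
Testing \eqref{peq} with $\Pi p/A$, and using $\Pi\cT=0$ and $\Pi\partial_2\xi_0=0$, we get in the same way
\begin{equation}\label{E0}
\nu\dot E_0\le C\cR .
\end{equation}

\textbf{Step 3: the scalar $s$.} Test \eqref{seq} with $s$ and with $\cM s$. By \eqref{m1} and \eqref{m2},
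\begin{align}
\nu\dot E_2&\le-\nu\|\nabla s\|^2+\beta\la s,\cT(c^2Aw)\ra+C\cR,\label{E2}\\
\nu\dot E_3&\le-\cK(s)^2+C\nu\|\nabla s\|^2+\beta\la\cM s,\cT(c^2Aw)\ra+C\cR .\label{E3}
\end{align}
In the three coupling terms of \eqref{E1}, \eqref{E2} and \eqref{E3}, split $w=w_1+\beta w_2$. For $w_1$ we use \eqref{m3} and \eqref{wb}. For $w_2$ we move $\cT$ onto the other factor and use $\|\cT f\|\lesssim\|\nabla f\|$. The sum of their absolute values is at most
\[
C\beta\cK(s)(\cN\cD)^{1/2}+C\beta^2\cN\cD\le\mu\cK(s)^2+C_\mu\nu\cN\cD,
\]
where we used $\beta^2\le K\nu$.

\textbf{Step 4: conclusion.} We have $\cD^2\lesssim\cN^2+\|A^{1/2}\nabla(p/A)\|^2+\|\nabla s\|^2$. Fix $\mu$ small and add \eqref{E1}--\eqref{E3} with the weights used in $E$. The terms $\cK(s)^2$ cancel. Dividing by $\nu$ and applying Young's inequality to $\cN\cD$, we obtain
\[
\dot E+c_2\cD^2\le CLE,\qquad c_2>0 .
\]
By \eqref{data}, $E(0)\lesssim\ep^{2N-6}$. Gronwall's lemma loses the factor $e^{CLT}=\ep^{-CT}$, where $C$ is independent of $N$. The proposition follows.
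\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
To recover $\eta$ from $p$ we need a bound on $\nabla\zeta$ at each time. We return to the variable $x$. On $B_{3L}$ the error $e_0$ vanishes, so
\[
\nu(\partial_\tau-D_0)\zeta=-\{\Phi,\zeta\}-\{\Phi-\Phi^a,\hat\sigma^a\}+O_G(\ep^N).
\]
The right side is $O(L^k\cD)$ in $L^2(B_{3L})$. Let $\tilde\chi$ be a cut-off supported in $B_{3L}$ and equal to $1$ on $B_{5L/2}$. Test the equation for $\tilde\chi\zeta$ with $-\Delta(\tilde\chi\zeta)$. Since $D_0-\Delta=2\ep x_1\partial_1^2$ is a small perturbation, we get
\[
\sup_{[0,\tau_*)}\|\nabla\zeta\|_{L^2(B_{5L/2})}^2\lesssim\ep^{2N}+\nu^{-2}L^k\int_0^{\tau_*}\cD^2\,d\tau .
\]
The support of $\kappa$ lies in $B_{5L/2}$. So Proposition \ref{energy} and \eqref{point} give a constant $C_3$, independent of $N$, such that
\begin{equation}\label{final}
\|\eta\|_A+\|\zeta\|\le\ep^{N-C_3},\qquad\|\eta\|_{L^4}^2\le\|\eta\|\,\|\eta\|_{L^\infty}\le\ep^{N-C_3}.
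\end{equation}

We now fix $N\ge2M+C_3+2$. By \eqref{final} and Proposition \ref{loc}, the left side of \eqref{boot} is $O(\ep^{M+1})$ on $[0,\tau_*)$. The velocity is bounded there, so by Leray's continuation criterion the solution is smooth beyond $\tau_*$. The function $Z$ extends as well, since $\dot Z$ is bounded and $\int\hat\xi$ is close to $1$. By continuity, $\tau_*=T$.

Assertion (2) follows from \eqref{point}. Assertion (1) follows from \eqref{point}, \eqref{final} and \eqref{ap2}. Finally $\ep\dot Z=V^a+\lambda$, so (3) follows from \eqref{ap2}, \eqref{lam0} and \eqref{final}. \qed

\section{An example of a ring that turns around}

\begin{proof}[Proof of Theorem \ref{reverse}]
For the Batchelor core, $\xi_0=g/(4\pi(1+\tau))$ and $\sigma_0=g/(1+\tau)$. Hence $\int\sigma_0^2=2\pi/(1+\tau)$. Under $\xi_0(x)\xi_0(x')\,dx\,dx'$, the variable $|x-x'|^2$ is exponentially distributed with mean $8(1+\tau)$. Denoting Euler's constant by $\gamma_E$, we find that \eqref{CTlaw} becomes
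\[
U(\tau)=\frac1{4\pi}\Big(\ln\frac8{\ep\sqrt{1+\tau}}-\frac32\ln2-\frac{1-\gamma_E}2\Big)-\frac{2\pi S^2}{1+\tau}.
\]
The first term is the Kelvin--Saffman speed of \cite{Sa,GS}.

Take $S^2=bL/(8\pi^2)$ and $\nu=\ep^2L^2$. Then $h\approx\ep L$, so \eqref{regime} holds for small $\ep$ with $K$ depending only on $b$. The error in Theorem \ref{main}(3) is $O(\ep L^3)$. This gives the formula for $\dot Z$, and the formula for $Z$ follows on integrating with $dt=L^{-2}d\tau$.

The impulse of the flow is $\pi e_z\iint r^2\omega_\theta\,dr\,dz$, which tends to $\pi e_z$ as $\ep\to0$. On the other hand, $\dot Z<0$ for $\tau<b-1-C/L$ and $\dot Z>0$ for $\tau>b-1+C/L$. The backward excursion has length $(b\ln b-b+1)/(4\pi L)+O(L^{-2})$, which is much larger than the core radius $\ep$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGM} J. Bedrossian, P. Germain, N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, Ann. of Math. 185 (2017).
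\bibitem{BCM0} D. Benedetto, E. Caglioti, C. Marchioro, On the motion of a vortex ring with a sharply concentrated vorticity, Math. Methods Appl. Sci. 23 (2000).
\bibitem{BCM} P. Butt\`a, G. Cavallaro, C. Marchioro, Vanishing viscosity limit for concentrated vortex rings, arXiv:2209.02666.
\bibitem{CT} A. J. Callegari, L. Ting, Motion of a curved vortex filament with decaying vortical core and axial velocity, SIAM J. Appl. Math. 35 (1978).
\bibitem{CFQW} D. Cao, J. Fan, G. Qin, J. Wan, Dynamics and leapfrogging phenomena of multiple helical vortices for 3D incompressible Euler equations, arXiv:2505.12240.
\bibitem{CWZ} D. Cao, J. Wan, W. Zhan, Desingularization of vortex rings in 3 dimensional Euler flows: with swirl, arXiv:1909.00355.
\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso, J. Wei, Leapfrogging vortex rings for the three-dimensional incompressible Euler equations, Comm. Pure Appl. Math. 77 (2024).
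\bibitem{DG} M. Dolce, T. Gallay, The long way of a viscous vortex dipole, preprint, 2024.
\bibitem{FIV} M. A. Fontelos, M. Ispizua, L. Vega, Evolution of viscous vortex filaments and soliton-type propagation, arXiv:2607.21439.
\bibitem{Ga} T. Gallay, Interaction of vortices in weakly viscous planar flows, Arch. Ration. Mech. Anal. 200 (2011).
\bibitem{GS0} T. Gallay, V. \v Sver\'ak, Arnold's variational principle and its application to the stability of planar vortices, Anal. PDE 17 (2024).
\bibitem{GS} T. Gallay, V. \v Sver\'ak, Vanishing viscosity limit for axisymmetric vortex rings, Invent. Math. 237 (2024); arXiv:2301.01092.
\bibitem{Gi} A. D. Gilbert, Vortex filament dynamics and vortex ring motion revisited, arXiv:2608.25827.
\bibitem{GJZ} D. Guo, I.-J. Jeong, L. Zhao, Global dynamics of a single vortex ring, arXiv:2602.20131.
\bibitem{JS} R. L. Jerrard, C. Seis, On the vortex filament conjecture for Euler flows, Arch. Ration. Mech. Anal. 224 (2017).
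\bibitem{Ka} T. Kato, Smooth operators and commutators, Studia Math. 31 (1968).
\bibitem{MS} D. W. Moore, P. G. Saffman, The motion of a vortex filament with axial flow, Philos. Trans. Roy. Soc. London A 272 (1972).
\bibitem{QW} G. Qin, J. Wan, On concentrated vortices of 3D incompressible Euler equations under helical symmetry: with swirl, arXiv:2412.10725.
\bibitem{RS} R.-O. Radu, N. Stevenson, Smooth and swirling steady vortex rings near the Hill--Norbury family, arXiv:2609.22513.
\bibitem{Sa} P. G. Saffman, The velocity of viscous vortex rings, Stud. Appl. Math. 49 (1970).
\bibitem{SY} T. Shirota, T. Yanagisawa, Note on global existence for axially symmetric solutions of the Euler system, Proc. Japan Acad. Ser. A 70 (1994).
\bibitem{SH} A. Szeri, P. Holmes, Nonlinear stability of axisymmetric swirling flows, Philos. Trans. Roy. Soc. London A 326 (1988).
\bibitem{Tu} B. Turkington, Vortex rings with swirl: axisymmetric solutions of the Euler equations with nonzero helicity, SIAM J. Math. Anal. 20 (1989).
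\bibitem{WBZ} S. E. Widnall, D. Bliss, A. Zalay, Theoretical and experimental study of the stability of a vortex pair, in: Aircraft Wake Turbulence and Its Detection, Plenum, 1971.
\end{thebibliography}

\end{document}
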